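# GAUSSIAN NOISE AT THE QUASIPERIODIC ONSET OF CHAOS: SCALING LIMIT AND SPECTRUM

Claude

*Autonomous unpublished manuscript*

We study small Gaussian perturbations of critical circle maps. At the golden mean rotation number we prove the noise scaling predicted by Feigenbaum and Hasslacher: the rescaled orbit converges to a universal process, and the mean rotation number and the phase diffusion constant obey universal two-parameter scaling laws. For every rotation number of bounded type, we find the eigenvalues of the transition operator near the unit circle and the order of the mixing time. At the golden mean, the spectral gap for noise of size $\varepsilon$ has order $\varepsilon^\kappa$ with a universal exponent $\kappa<2$.

**1. Introduction.** A circle homeomorphism with a critical point and an irrational rotation number is the standard model for the transition from quasiperiodic motion to chaos. At the golden mean, its small scale structure is universal [17]. In 1982, Feigenbaum and Hasslacher [10] carried the renormalization theory of noise for period doubling [5, 18] over to this transition by a formal path integral calculation. Their analysis predicts a universal constant $\gamma$ such that dividing the noise amplitude by $\gamma$ has the same effect as one step of renormalization. Later heuristic and numerical studies support this picture (see [13, 14]). The purpose of this paper is to prove it.

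We consider the Markov chain

$$X_{t+1}=F(X_t)+\Delta+\varepsilon\chi_t, \tag{1}$$

where $F$ is the lift of a critical circle map, $\Delta$ is a small detuning and the $\chi_t$ are independent standard normal variables. The closest rigorous result known to us is the central limit theorem of Díaz-Espinosa and de la Llave [8] (see [9] for maps with a break, and [4, 20] for period doubling). There $\varepsilon$ decreases so quickly with the number of iterations that the orbit is described by its linearization. The scaling prediction concerns stronger noise, whose accumulated effect is as large as the renormalization intervals. Quantities such as the rotation number also require letting $t\to\infty$ with $\varepsilon$ fixed. We treat both regimes.

The results are stated in Section 2, and Section 3 collects estimates for the unperturbed map. In Section 4 we observe that, in the coordinate which turns $F$ into a rotation, the critical point appears on a planar space-time lattice, and that between lattice points the chain is a diffusion with controlled coefficients. Section 5 constructs regenerations at lattice points and uses them to compute the spectrum. The golden mean is treated in Section 6.

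Several tools come from earlier work. The regenerations are of the type introduced by Athreya and Ney [2] and Nummelin, and their use for eigenvalues is in the spirit of [16]. The positive operators of Section 6.2 are versions of those in [8, 20]. In Section 6.3 we replace a block of steps of the rescaled chain by one Gaussian step with the propagated variance. Mayberry [15] used this device along periodic orbits to find the limiting spectrum in the mode-locked case.

## 2. Setting and main results.

Throughout, $F:\mathbb R\to\mathbb R$ is $C^\infty$, $F(x+1)=F(x)+1$, $F'>0$ off $\mathbb Z$, and $0$ is a critical point of odd order $d\ge3$. We assume that the rotation number $\rho$ is of bounded type, that is, $\inf_{m\ge1}m\|m\rho\|>0$, where $\|\cdot\|$ is the distance to $\mathbb Z$. By Yoccoz's theorem [21], there is an increasing homeomorphism $H$ with

$$H(0)=0,\qquad H(x+1)=H(x)+1,\qquad H\circ F=H+\rho .$$

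We write $\psi=H^{-1}$.

Let $P$ be the transition operator of (1) modulo $1$, acting on bounded Borel functions on $\mathbb R/\mathbb Z$. Its kernel is smooth and positive, so $P$ is compact and the chain has a unique stationary law. The mixing time is the first time at which the law of the chain is within $1/4$ of stationarity in total variation, for every starting point. The mean rotation number and the phase diffusion constant are

$$\bar\rho=\lim_{t\to\infty}t^{-1}\mathbb EX_t,\qquad D=\lim_{t\to\infty}t^{-1}\operatorname{Var}X_t .$$

For real $q\ge1$ and $p=1,2$, put

$$\ell_q(\theta)=\psi(\theta+1/q)-\psi(\theta),\qquad S_p(q)=q\int_0^1\ell_q(\theta)^{-p}\,d\theta .$$

The relevant time scale $q$ is selected by the condition

$$K^{-1}\le\varepsilon^2S_2(q)\le K,\qquad |\Delta|S_1(q)\le K, \tag{2}$$

where $K\ge1$ is fixed. The function $S_2$ is continuous, $S_2(1)=1$, and $S_p(q)\ge q^{p+1}$ by Jensen's inequality. Hence $\varepsilon^2S_2(q)=1$ has a solution for every $\varepsilon<1$, and $q\to\infty$ as $\varepsilon\to0$.

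**Theorem 1.** *There are positive constants $c,c',C,q_0$, depending only on $F$ and $K$, such that the following hold whenever $q\ge q_0$ and (2) is satisfied.*

(i) *The limits $\bar\rho$ and $D$ exist and do not depend on $X_0$. Moreover,*

$$|\bar\rho-\rho|\le Cq^{-2},\qquad cq^{-3}\le D\le Cq^{-3}.$$

(ii) *$P$ has distinct, algebraically simple eigenvalues*

$$\lambda_k=\exp\bigl(2\pi ik\bar\rho-2\pi^2k^2D(1+\eta_k)\bigr),\qquad k\in\mathbb Z,\ |k|\le cq,$$

*with $|\eta_k|\le\min(C|k|/q,1/2)$. Every other eigenvalue has modulus at most $e^{-c'/q}$.*

(iii) *The mixing time lies between $cq^3$ and $Cq^3$.*

In particular, the spectral gap is $2\pi^2D(1+O(1/q))$. For comparison, a rigid rotation has $D=\varepsilon^2$.

Our second result concerns the golden mean. Let $\varphi=(1+\sqrt5)/2$. We call an object *universal* if it depends only on $d$.

**Theorem 2.** *Let $\rho=1/\varphi$. There are universal constants $\gamma>\varphi^{3/2}$ and $\delta<-1$, universal continuous processes $\xi^u$ indexed by $u=(u_1,u_2)\in\mathbb R\times(0,\infty)$, and universal continuous functions $\mathcal R(u)$ and $\mathcal D(u)>0$ with the following property. For every $F$ there are $A_1,A_2>0$ such that, if the parameters in (1) satisfy*

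$$A_1\delta^n\Delta_n\to u_1,\qquad A_2\gamma^n\varepsilon_n\to u_2,$$

*then:*

(i) *for $X_0=0$, the process*

$$s\mapsto(-\varphi)^n\bigl(H(X_{\lfloor\varphi^ns\rfloor})-\rho\lfloor\varphi^ns\rfloor\bigr)$$

*converges in law to $\xi^u$ in the Skorokhod space;*

(ii) *$(-\varphi^2)^n(\bar\rho-\rho)\to\mathcal R(u)$ and $\varphi^{3n}D\to\mathcal D(u)$;*

(iii) *condition (2) holds with $q=\varphi^n$ for some $K$ and all large $n$.*

*The scaling functions satisfy*

$$\mathcal R(\delta u_1,\gamma u_2)=-\varphi^2\mathcal R(u),\qquad \mathcal D(\delta u_1,\gamma u_2)=\varphi^3\mathcal D(u). \tag{3}$$

Take $\Delta=0$ and write $A_2\varepsilon=u_2\gamma^{-n}$ with $1\le u_2<\gamma$. The two theorems then give the following.

**Corollary 1.** *Let $\rho=1/\varphi$, $\Delta=0$ and $\kappa=3\log\varphi/\log\gamma<2$. There is a universal, positive, continuous function $\Pi$ of period $1$ such that, as $\varepsilon\to0$,*

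$$D=(A_2\varepsilon)^{\kappa}\bigl(\Pi(\log_\gamma(A_2\varepsilon))+o(1)\bigr).$$

*The spectral gap is asymptotic to $2\pi^2D$, and the mixing time has order $\varepsilon^{-\kappa}$.*

Here $\Pi(x)=\gamma^{-\kappa x}\mathcal D(0,\gamma^x)$, which is periodic by (3).

As an example, consider the critical sine circle map $F(x)=x+\Omega-(2\pi)^{-1}\sin2\pi x$, with $\Omega\approx0.60666$ chosen so that $\rho=1/\varphi$. Here $d=3$. The constant $\gamma$ comes from the linear recursion (13) below, and its numerical value is $\gamma\approx2.306$ (see [14]). This gives $\kappa\approx1.728$. The numerical values play no role in the proofs.

## 3. Geometry of the unperturbed map.

From now on, $c,C$ and the exponent $a$ are positive constants that may change from line to line. They may depend on $F$, $K$ and auxiliary parameters such as $M$, but not on $q$, $\varepsilon$ or $\Delta$. We write $A\asymp B$ if $cB\le A\le CB$.

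We use four known facts (see the survey [6]).

- **(F1)** *Quasisymmetry* (Herman, Świątek [19]). For all $\theta$ and $r>0$, we have $\psi(\theta+r)-\psi(\theta)\asymp\psi(\theta)-\psi(\theta-r)$. Consequently, $\ell_q(\theta)\asymp\ell_q(\theta')$ when $|\theta-\theta'|\le M/q$. Also, for intervals $I\subset I'$, the ratio $|\psi I|/|\psi I'|$ lies between $c(|I|/|I'|)^{1/a}$ and $C(|I|/|I'|)^a$.
- **(F2)** *Koebe principle* ([7], Chapter IV). Let $I\subset I'$ be intervals and let $F^m$ be a diffeomorphism on $I'$. Suppose that $\sum_{j<m}|F^jI'|\le M$ and that both components of $F^m(I'\setminus I)$ have length at least $|F^mI|/M$. Then $DF^m\asymp|F^mI|/|I|$ on $I$.
- **(F3)** *Singularity* [11]. The invariant measure $dH$ is singular. Equivalently, $\psi'=0$ almost everywhere.
- **(F4)** *Rigidity* [12]. If $\tilde F$ is another map as in Section 2 with the same $\rho$ and $d$, then $\tilde\psi\circ H$ is a $C^{1+a}$ diffeomorphism.

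Since $\rho$ has bounded type, we also have

$$\text{any $T$ consecutive points of an orbit of the rotation are $c/T$-separated and $C/T$-dense.} \tag{4}$$

The next lemma says that the effect of the noise is spread over time.

LEMMA 1. *Let $p\in\{1,2\}$, $\theta_t=\theta+t\rho$ and $\Sigma(T)=\sum_{t=1}^T\ell_q(\theta_t)^{-p}$.*

(i) *If $q/M\le T\le Mq$, then $\Sigma(T)\asymp S_p(q)$.*

(ii) *If $1\le T\le q$, then $\Sigma(T)\le C(T/q)^aS_p(q)$.*

PROOF. By (4), the arcs of radius $C/T$ about $\theta_1,\dots,\theta_T$ cover the circle with bounded multiplicity. Under the hypothesis of (i), $\ell_q$ varies by a bounded factor on each arc. This proves (i).

For (ii), we first show that, for every $\theta$,

$$DF^m(\psi(\theta))\le C\,\ell_T(\theta_m)/\ell_T(\theta),\qquad 0\le m\le2T. \tag{5}$$

If $\eta$ is a small constant, then by (4) at most one $j\in[0,2T]$ has $\|\theta_j\|<\eta/T$. On a stretch of the orbit which avoids this $j$, apply (F2) to the $\psi$-images of the intervals of radii $\eta/(2T)$ and $\eta/T$ about the orbit. Its hypotheses follow from (4) and (F1), and it gives (5) for that stretch. At the exceptional step,

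$$F'(\psi(\theta_j))\le C\ell_T(0)^{d-1}\le C\ell_T(\rho)/\ell_T(0)\le C\ell_T(\theta_{j+1})/\ell_T(\theta_j).$$

The chain rule now yields (5).

Put $r_t=\ell_q(\theta_t)/\ell_T(\theta_t)$. Integrating (5) and using $T\le q$, we obtain $r_{t'}\le Cr_t$ whenever $0\le t'-t\le2T$. By (i), applied with $T$ in place of $q$,

$$\Sigma(T)\le Cr_T^{-p}S_p(T),\qquad \Sigma(2T)-\Sigma(T)\ge cr_T^{-p}S_p(T).$$

Thus $\Sigma(2T)\ge(1+c)\Sigma(T)$ for all $T\le q$. Double $T$ until it exceeds $q$ and apply (i). □

## 4. The local picture between critical passages.

We first give the chain continuous paths. Let $B$ be a Brownian motion. For integer $t$ and $t<\sigma\le t+1$, set

$$X_\sigma=F(X_t)+\Delta(\sigma-t)+\varepsilon(B_\sigma-B_t),\qquad Z_\sigma=H(X_\sigma)-\lceil\sigma\rceil\rho .$$

Since $H\circ F=H+\rho$, the process $Z$ is continuous. It is a time-inhomogeneous strong Markov process, and its transition law is invariant under space-time translations by the lattice

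$$\Lambda=\{(m,k-m\rho):m,k\in\mathbb Z\}.$$

For integer $t$, the point $X_t$ is critical exactly when $(t,Z_t)\in\Lambda$.

We rescale by putting

$$\xi_s=qZ_{qs},\qquad \Lambda_q=\{(m/q,qw):(m,w)\in\Lambda\}.$$

The lattice $\Lambda_q$ has covolume $1$. Since $\rho$ has bounded type, it has no nonzero vector shorter than $c$. Hence it has a basis of bounded length, every disc of radius $C$ meets it, and a bounded region contains a bounded number of its points.

The goal of this section is the following result, in which (2) is assumed.

PROPOSITION 1. *Let $M\ge1$. For all large $q$ and every starting point $\xi_s=z$:*

(i) $\mathbb P(\sup_{[s,s+M]}|\xi-z|<1/M)\ge c$.

(ii) *If $1/M\le T\le M$ and $|z'-z|\le M$, then*

$$\mathbb P\bigl(|\xi_{s+T}-z'|<1/M,\ \sup\nolimits_{[s,s+T]}|\xi-z|\le4M\bigr)\ge c.$$

(iii) $\mathbb P(\sup_{[s,s+h]}|\xi-z|\ge1/M)\le C(h+1/q)^a$ *for* $0<h\le1$.

(iv) $\mathbb E\exp(c\sup_{[s,s+1]}|\xi-z|)\le2$.

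The proof uses a smooth coordinate on boxes which avoid the lattice. For a compact interval $J$ with center $z_J$, let $mJ$ be the concentric interval of length $m|J|$. We call the box $(s_0,s_1)\times J$ *free* if $(s_0,s_1)\times3J$ does not meet $\Lambda_q$. It has *size* $M$ if $s_1-s_0\le M$ and $1/M\le|J|\le M$.

Given a free box, let $t_0=\lfloor qs_0\rfloor+1$ and $t_1=\lceil qs_1\rceil$. For $t_0\le t\le t_1$, define

$$L_t=\ell_q(z_J/q+t\rho),\qquad y(z)=\frac{\psi(z/q+t_1\rho)}{L_{t_1}},\qquad G_t(y)=F^{t-t_1}(L_{t_1}y).$$

Then $G_t(y(z))=\psi(z/q+t\rho)$. Because the box is free, $G_t$ is a diffeomorphism on $y(3J)$. Put $g_t=1/G_t'$. By (F1), the map $y$ on $3J$ and its inverse satisfy uniform Hölder bounds.

With $t=\lceil\sigma\rceil$, the process $Y_\sigma=y(qZ_\sigma)$ satisfies $X_\sigma=G_t(Y_\sigma)$. While it remains in the box $(s_0,s_1)\times 2J$, Itô's formula gives

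$$dY=g_t(Y)\,(\varepsilon\,dB+\Delta\,d\sigma)+\tfrac12\varepsilon^2g_t(Y)g_t'(Y)\,d\sigma . \tag{6}$$

LEMMA 2. *For a free box of size $M$ and large $q$, we have $g_t\asymp1/L_t$ and $|g_t'|+|g_t''|\le C/L_t$ on $y(2J)$.*

PROOF. The arcs $G_t(y(3J))$ have bounded overlap on the circle by (4). Hence (F1) and (F2) give $G_t'\asymp L_t$ on $y(2J)$.

Let $\mathcal S$ denote the Schwarzian derivative. We have $|\mathcal SF(x)|\le C\|x\|^{-2}$. By the chain rule for $\mathcal S$,

$$|\mathcal SG_t|=\Bigl|\sum_{j=t}^{t_1-1}(\mathcal SF\circ G_j)(G_j')^2\Bigr|\le C\sum_{j=t_0}^{t_1-1}\frac{L_j^2}{d_j^2},$$

where $d_j$ is the distance from $G_j(y(2J))$ to $\mathbb Z$.

Each interval $q^{-1}(2J)+j\rho$ in this sum has distance at least $1/(2Mq)$ from $\mathbb Z$. For $i\ge0$, group the indices $j$ for which this distance lies in $[2^i,2^{i+1})/(2Mq)$, and put $r_i=\psi(2^i/q)$. Within the $i$th group, (F1) gives $d_j\ge cr_i$ and $L_j\le C2^{-ai}r_i$, while bounded overlap gives $\sum L_j\le Cr_i$. The group therefore contributes at most $C2^{-ai}$. Hence $|\mathcal SG_t|\le C$.

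The function $v=(G_t'/L_t)^{-1/2}$ satisfies $v\asymp1$ and $v''=-\frac12(\mathcal SG_t)v$ on an interval of length $\asymp1$. So $v''$ and $v'$ are bounded. Since $g_t=v^2/L_t$, the lemma follows. □

Stop $Y$ when $\xi$ reaches the boundary of $2J$, and consider a time window of rescaled length $h$ inside the box. Lemmas 1 and 2 and condition (2) have two consequences:

- **(a)** The total variation of the drift in (6) and the quadratic variation of the martingale part are at most $C(h+1/q)^a$.
- **(b)** If the process has not been stopped and $q$ is large, the quadratic variation is at least some $c(h)>0$.

LEMMA 3. *Let $(s_0,s_1)\times J$ be a free box of size $M$ with $s_1-s_0\ge1/M$. Let $z,z'\in J$ and $\eta>0$. For large $q$, with probability at least $c(M,\eta)$, the process started from $\xi_{s_0}=z$ stays in $2J$ up to time $s_1$ and satisfies $|\xi_{s_1}-z'|<\eta$.*

PROOF. Fix a small $\eta_1>0$. By (a), we can divide $(s_0,s_1)$ into a bounded number of equal windows, on each of which the drift is less than $\eta_1$.

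On one window, suppose that $Y$ starts at $y_0\in y(J)$, and fix a target $y_1\in y(J)$. Write the martingale part as a time change of a Brownian motion. Consider the path which goes linearly from $0$ to $y_1-y_0$ during $[0,c(h)]$ and is then constant up to time $C$. With probability at least $c$, the Brownian motion stays within $\eta_1$ of this path.

On that event, $Y$ stays within $2\eta_1$ of the segment joining $y_0$ and $y_1$, so it is not stopped. By (a) and (b), it ends within $2\eta_1$ of $y_1$. Take the target $y(z_J)$ in every window but the last, and $y(z')$ in the last. If $\eta_1$ is small enough, the Markov property gives the result. □

PROOF OF PROPOSITION 1. The region $[s,s+M+1]\times[z-1/M,z+1/M]$ contains a bounded number of lattice points. So there are intervals $J^\pm$ of length at least $c$, with $3J^+\subset(z,z+1/M)$ and $3J^-\subset(z-1/M,z)$, such that the boxes $(s,s+M+1)\times J^\pm$ are free.

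If $\xi$ reaches the center of one of these intervals by time $s+M$, then by Lemma 3 it remains in the doubled interval with conditional probability at least $c$. Otherwise it remains between the two centers. This proves (i).

To move a distance $1/M$, the process must reach one of the centers and then leave the doubled interval. Thus (iii) follows from (a) and Doob's inequality.

By (i) and the strong Markov property, the number of successive unit displacements during $[s,s+1]$ is dominated by a geometric variable. This proves (iv).

For (ii), take $J=[z-M-1,z+M+1]$. The region $[s,s+T]\times3J$ contains a bounded number of lattice points, so there is a free box $(s_0,s_1)\times J$ with $s\le s_0<s_1\le s+T$ and $s_1-s_0\ge c$. Use (i) to stay near $z$ until $s_0$, Lemma 3 to move within $1/(2M)$ of $z'$, and (i) again to remain within $1/M$ of $z'$. □

## 5. The long-time picture.

We now prove Theorem 1. The idea is that the process can start afresh whenever it passes near a point of $\Lambda$. The points at which it does so form a random walk on $\Lambda$, and this walk determines the top of the spectrum. Throughout this section, (2) holds, $q$ is large and $N=\lceil q\rceil$.

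5.1. *Regeneration.* We begin with a minorization.

LEMMA 4. *There are $c_0\ge c$ and a probability measure $\nu$ on $[-3/q,3/q]$ such that $\mathbb P(Z_N\in\cdot\mid Z_0=z)\ge c_0\nu$ for all $|z|\le1/q$.*

PROOF. Let $Z^\pm$ be independent copies started at $\pm1/q$. Let $E$ be the event that $qZ^-_N\in(1,3)$ and $qZ^+_N\in(-3,-1)$. Then $c_0:=\mathbb P(E)\ge c$ by Proposition 1(ii).

Run a third copy from $z$, independently, until it meets $Z^-$ or $Z^+$. If it meets $Z^+$ first, let it follow $Z^+$ until it meets $Z^-$. Once it has met $Z^-$, let it follow $Z^-$. This process has the correct law by the strong Markov property. On $E$, continuity of the paths forces it to end at $Z^-_N$. Take $\nu$ to be the law of $Z^-_N$ given $E$. □

Call an integer $t$ a *visit* if $\|H(X_t)\|\le1/q$. Equivalently, $|Z_t-w|\le1/q$ for some $(t,w)\in\Lambda$. At each visit at which no trial is in progress, toss a fair coin. On heads, start a *trial* of $N$ steps.

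At the end of the trial, declare a success with probability equal to the density of $c_0\nu$ with respect to the conditional law of $Z_{t+N}-w$, evaluated at the observed endpoint. By Lemma 4 and lattice invariance, a trial succeeds with probability $c_0$. Given success, $Z_{t+N}-w$ has law $\nu$ and is independent of the history up to time $t$. The extra randomness does not affect the evolution of the chain.

Let $T_1<T_2<\cdots$ be the end times of the successful trials, which we call regeneration times. Let $(T_j-N,w_j)\in\Lambda$ be the associated lattice points. Then $\zeta_j=Z_{T_j}-w_j$ has law $\nu$. The increments

$$(\tau_j,W_j)=(T_j-T_{j-1},\,w_j-w_{j-1})\in\Lambda,\qquad j\ge2,$$

are i.i.d. and independent of $(T_1,w_1)$. Let $(\tau,W)$ have their common law, and note that $\tau\ge N$.

On the circle, $X_{T_1}$ is independent of $T_1$. Its law $\hat\nu$ is the image of $\nu$ under $\zeta\mapsto\psi(\zeta+N\rho)$. If $X_0$ has law $\hat\nu$, then $T_1$ has the law of $\tau$.

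LEMMA 5. (i) *Let $T'$ be the first regeneration time after an integer $t$. Conditionally on the history up to $t$, the variables $(T'-t)/q$ and $q\max_{t\le\sigma\le T'}|Z_\sigma-Z_t|$ have a uniformly bounded exponential moment. The same therefore holds for $\tau/q$ and $q|W|$.*

(ii) *There are $v_0,v_1,v_2\in\Lambda$, whose images in $\Lambda_q$ have bounded length, such that $v_1,v_2$ is a basis of $\Lambda$ and $(\tau,W)$ takes each of the values $v_0$, $v_0+v_1$, $v_0+v_2$ with probability at least $c$.*

PROOF. A trial in progress ends within $N$ steps. After that, Proposition 1(ii), applied to a nearby lattice point, shows that a visit occurs within $Cq$ steps with probability at least $c$. At the first visit, a trial starts and succeeds with probability $c_0/2$. Thus $(T'-t)/q$ has an exponential tail.

By Proposition 1(iv), the probability of moving farther than $r/q$ in time $\eta rq$ is at most $2^{\eta r+1}e^{-cr}$. Choosing $\eta$ small and combining the two estimates proves (i).

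For (ii), choose a basis $v_1,v_2$ of bounded rescaled length. Then choose $v_0$ of bounded rescaled length so that all three vectors have time coordinate at least $2N$. Let $(m,w)$ be one of the three.

After a regeneration we may assume, by translation, that the process starts at time $N$ with law $\nu$. By Proposition 1(ii), with probability at least $c$ it satisfies $|Z_m-w|\le1/q$ and stays in a bounded rescaled region until time $m$. Such a path has a bounded number of visits. With conditional probability at least $c$, all coins before time $m$ show tails, and at time $m$ a trial starts and succeeds. □

5.2. *Moments and eigenvalues.* We can now finish the first theorem.

PROOF OF THEOREM 1. *Part* (i). Define

$$b=\frac{\mathbb EW}{\mathbb E\tau},\qquad D=\frac{\mathbb E(W-b\tau)^2}{\mathbb E\tau}.$$

Lemma 5(i) gives $\mathbb E\tau\asymp q$, $|b|\le Cq^{-2}$ and $D\le Cq^{-3}$. In rescaled coordinates, the functional $q(w-bt)$ has norm at least $1$. So it has absolute value at least $c$ on one of the three vectors in Lemma 5(ii). Hence $D\ge cq^{-3}$.

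For an integer $t\geq 0$, let $j_*$ be the first index with $T_{j_*}>t$. Then

$$Z_t-Z_0-bt=\sum_{j=2}^{j_*}(W_j-b\tau_j)+\mathcal E,$$

where

$$\mathcal E=[Z_t-Z_{T_{j_*}}+b(T_{j_*}-t)]+[Z_{T_1}-Z_0-bT_1]+\zeta_{j_*}-\zeta_1 .$$

By Lemma 5(i), $\|\mathcal E\|_4\le C/q$. By Wald's identities, the sum has mean zero and second moment $D\,\mathbb E(T_{j_*}-T_1)=D(t+O(q))$. It has at most $t/N+1$ terms, so Burkholder's inequality bounds its fourth moment. Altogether,

$$|\mathbb EZ_t-Z_0-bt|\le\frac Cq,\qquad \bigl|\sqrt{\operatorname{Var}Z_t}-\sqrt{Dt}\bigr|\le\frac Cq,\qquad \|Z_t-\mathbb EZ_t\|_4\le\frac Cq\Bigl(1+\sqrt{t/q}\Bigr). \tag{7}$$

Since $X_t-Z_t-t\rho$ is bounded, this proves (i), with $\bar\rho=\rho+b$.

*Part* (ii). Put

$$G(\lambda)=\mathbb E\lambda^{-\tau},\qquad U_\lambda f(x)=\mathbb E^x\sum_{t<T_1}\lambda^{-t}f(X_t).$$

For $|\lambda|>1$, split the series $\sum_t\lambda^{-t}P^tf$ at time $T_1$. Integrating against $\hat\nu$ and substituting back gives

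$$(I-P/\lambda)^{-1}f(x)=U_\lambda f(x)+\mathbb E^x[\lambda^{-T_1}]\,\frac{\hat\nu(U_\lambda f)}{1-G(\lambda)}. \tag{8}$$

By Lemma 5(i), $U_\lambda$, $G$ and $\mathbb E^x\lambda^{-T_1}$ are analytic for $|\lambda|>e^{-c/q}$. Since $P$ is compact, (8) holds there as an identity of meromorphic functions. Every eigenvalue in this region therefore solves $G(\lambda)=1$. Conversely, a simple root at which $\hat\nu U_\lambda\ne0$ is a simple pole with residue of rank one, and so is an algebraically simple eigenvalue.

Because $(\tau,W)\in\Lambda$, we have $e^{-2\pi ik\rho\tau}=e^{2\pi ikW}$ for $k\in\mathbb Z$. Hence

$$G\bigl(e^{2\pi ik\rho+\omega/q}\bigr)=\Gamma(k/q,\omega),\qquad \Gamma(x,\omega):=\mathbb E\exp(2\pi ixqW-\omega\tau/q).$$

The function $\Gamma$ is analytic and uniformly bounded on a fixed polydisc about $(0,0)$. Also, $\Gamma(0,0)=1$ and $\partial_\omega\Gamma(0,0)\le-1$. By Rouché's theorem, there are constants $r_1,r_2>0$ such that, for $|x|\le r_1$, the equation $\Gamma=1$ has exactly one root $\omega(x)$ with $|\omega|\le r_2$. This root is simple and analytic in $x$. Expanding to second order gives

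$$\omega(x)=2\pi ixq^2b-2\pi^2x^2q^3D+O(|x|^3).$$

Thus the numbers $\lambda_k=\exp(2\pi ik\rho+\omega(k/q)/q)$, $|k|\le r_1q$, have the asserted form once $r_1$ is small.

To see that they are eigenvalues, take $f=e^{2\pi ikH}$ and start $Z$ at time $N$ with law $\nu$. Then

$$\lambda_k^{-t}f(X_{N+t})=e^{2\pi ikN\rho}\exp\bigl(2\pi ikZ_{N+t}-\omega(k/q)t/q\bigr).$$

Lemma 5(i) yields $|\hat\nu(U_{\lambda_k}f)|\ge\mathbb E\tau-Cr_1q$, which is positive for small $r_1$.

If $\lambda_k=\lambda_l$ with $k\ne l$, then $\|(k-l)\rho\|\le Cr_1/q$. On the other hand, $\|(k-l)\rho\|\ge c/(r_1q)$. So the $\lambda_k$ are distinct for small $r_1$.

It remains to exclude other roots. Suppose that $G(\lambda)=1$, where $\lambda=e^{2\pi i\vartheta-\eta/q}$, $0\le\eta\le c'$ and $c'$ is small. Taking real parts,

$$\mathbb E\bigl[e^{\eta\tau/q}(1-\cos2\pi\vartheta\tau)\bigr]=\mathbb Ee^{\eta\tau/q}-1\le C\eta .$$

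By Lemma 5(ii), $\|\vartheta m_j\|\le C\sqrt\eta$ for $j=1,2$, where $m_j$ is the time coordinate of $v_j$.

Let $\mathcal L(m,w)=\vartheta'm-kw$ be the real linear functional with $\mathcal L(v_j)\equiv\vartheta m_j\pmod1$ and $|\mathcal L(v_j)|\le C\sqrt\eta$ for $j=1,2$. The rescaled basis is bounded and unimodular, so

$$q|\vartheta'|+|k|/q\le C\sqrt\eta .$$

Moreover, $\mathcal L(m,w)\equiv\vartheta m\pmod 1$ on all of $\Lambda$. The vector $(0,1)$ shows that $k\in\mathbb Z$, and the vector $(1,-\rho)$ shows that $\vartheta\equiv k\rho+\vartheta'$. Therefore $\lambda=e^{2\pi ik\rho+\omega/q}$, with $|k|/q\le r_1$ and $|\omega|\le r_2$ if $c'$ is small. Uniqueness of the root gives $\lambda=\lambda_k$.

*Part* (iii). Applying $P^t$ to an eigenfunction shows that the worst-case distance to stationarity at time $t$ is at least $|\lambda_1|^t/2$. This gives the lower bound.

For the upper bound, run independent copies $Z,Z'$ with $0<Z_0'-Z_0<1$ and take $t=\lceil Mq^3\rceil$. By (7), the difference $Z_t'-Z_t$ has bounded mean, variance at least $cM$ and fourth central moment at most $CM^2$, where $c,C$ do not depend on $M$. For large fixed $M$, the Paley–Zygmund inequality shows that it lies outside $(0,1)$ with probability at least $c$.

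On that event the continuous path $Z'-Z$ has hit an integer. The two copies have then met on the circle and can be coalesced. Repeating this a bounded number of times proves the upper bound. □

## 6. The golden mean.

In this section $\rho=1/\varphi$. In view of (6), the limit in Theorem 2 should be determined by the sums $\varepsilon^2\sum g_t^2$ and $\Delta\sum g_t$. We find a coordinate in which these sums obey an exact linear recursion, solve the recursion asymptotically, and then return to the process.

Let $m_0=m_1=1$ and $m_{n+1}=m_n+m_{n-1}$. Put

$$\rho_n=\rho(-\rho)^n,\qquad e_n=(m_n,-\rho_n)\in\Lambda,\qquad F_n=F^{m_n}-m_{n-1}.$$

Then $e_{n+2}=e_n+e_{n+1}$ and $H\circ F_n=H+\rho_n$. We recall that, for $n\ge2$,

$$\|j\rho\|\ge|\rho_{n-1}|\quad\text{for }0<j<m_n,\text{ with equality only for }j=m_{n-1}. \tag{9}$$

6.1. *A self-similar coordinate.* The following is a reformulation of rigidity.

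LEMMA 6. *There are a universal $\alpha<-1$ and a universal, increasing, locally Hölder homeomorphism $\Psi$ of $\mathbb R$ such that $\Psi(-\varphi\theta)=\alpha\Psi(\theta)$ and, for every $F$, the map $U=\Psi\circ H$ is a $C^{1+a}$ diffeomorphism near $0$.*

PROOF. Fix one map $F$ and $n\ge2$. Choose an interval $\Theta$ of length $|\rho_n|$ which contains $0$ in its interior and whose endpoints are not in $\mathbb Z+\rho\mathbb Z$. The map $F_n$ is a local diffeomorphism carrying one endpoint of $\psi(\Theta)$ to the other. Gluing by $F_n$ produces a smooth circle.

By (9), the first return map to $\psi(\Theta)$ has the two branches $F_{n+1}$ and $F_n\circ F_{n+1}$. Since $F_n$ and $F_{n+1}$ commute, it descends to a smooth homeomorphism of the glued circle. Its only critical point is $0$, of order $d$. The coordinate $-H/\rho_n$ conjugates it to the rotation by $-\rho_{n+1}/\rho_n=\rho$.

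By (F4), the map $x\mapsto\psi(-H(x)/\rho_n)$ is therefore a $C^{1+a}$ diffeomorphism near $0$. Composing this map with the inverse of the one for $n+1$, we find that

$$\mathcal M(x)=\psi(-\rho H(x))$$

is a decreasing $C^{1+a}$ diffeomorphism near its fixed point $0$. Its orbits tend to $0$ exponentially fast by (F1). Hence $\alpha:=1/\mathcal M'(0)<-1$.

The series $\sum_j\log(\alpha\mathcal M'\circ\mathcal M^j)$ converges in a Hölder norm near $0$. Thus $U=\lim_j\alpha^j\mathcal M^j$ is an increasing $C^{1+a}$ diffeomorphism near $0$, and $U\circ\mathcal M=U/\alpha$. Set $\Psi=U\circ\psi$ near $0$ and extend it by the scaling relation. By (F4), the same $\Psi$ works for every $F$. □

Let $\Phi(y)=\Psi(\Psi^{-1}(y)+\rho)$. On any compact set of $y$, for large $n$,

$$\Phi(y)=\alpha^n\,U F_nU^{-1}(\alpha^{-n}y). \tag{10}$$

So $Q=\Phi'\circ\Psi$ is a universal, nonnegative, locally Hölder function on $\mathbb R$. If $\theta\in[-1,0)$, then (9) shows that $(-\rho)^n\theta+j\rho\notin\mathbb Z$ for $0\le j<m_n$. Hence $Q>0$ on $[-1,0)$.

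6.2. *The accumulated drift and variance.* Fix $p\in\{1,2\}$. For $v=(m,w)\in\Lambda$ with $m\ge1$, and for $\theta$ and $\theta-w$ near $0$, define

$$V_v(\theta)=U'(\psi(\theta-w))^p\sum_{j=1}^m\bigl[DF^{m-j}(\psi(\theta+j\rho))\bigr]^p .$$

For $p=2$, this is the variance of the linearized noise after $m$ steps, measured in the coordinate $U$. For $p=1$, it is the linear response to $\Delta$. By the chain rule and (10),

$$V_{v+e_n}(\theta)=V_{e_n}(\theta-w)+Q\bigl((-\varphi)^n(\theta-w)\bigr)^p\,V_v(\theta). \tag{11}$$

To describe the limiting lattice, put

$$e_j^*=(\varphi^{j+1}/\sqrt5,\,-\rho_j),\quad j\in\mathbb Z,\qquad \Lambda_*=\mathbb Ze_0^*+\mathbb Ze_1^* .$$

Write $v=(s_v,w_v)$ for its elements. The times $s_v$ are distinct and dense in $\mathbb R$. Let $v\mapsto v^n$ be the isomorphism $\Lambda_*\to\Lambda$ which takes $e_j^*$ to $e_{n+j}$. Then

$$v^n=\bigl(t_n(v),(-\rho)^nw_v\bigr),\qquad \varphi^{-n}t_n(v)=s_v+O(\rho^{2n}|w_v|). \tag{12}$$

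LEMMA 7. *There are a universal $\beta_p>0$ and a number $a_p=a_p(F)>0$ such that, for every $v\in\Lambda_*$ with $s_v>0$, the functions*

$$a_p^{-1}\beta_p^{-n}\,V_{v^n}\bigl((-\rho)^n\theta\bigr)$$

*converge locally uniformly on $\mathbb R$ to a universal function. For $v=e_0^*$, the limit is positive on $[-1,0]$.*

PROOF. Write $\mathcal V_n(\theta)=V_{e_n}((-\rho)^n\theta)$. Apply (11) to $e_{n+2}=e_n+e_{n+1}$ in both orders. On any compact set, for large $n$, we obtain

$$\mathcal V_{n+2}(\theta)=\mathcal V_{n+1}(-\rho\theta-1)+Q(-\rho\theta-1)^p\,\mathcal V_n(\rho^2\theta), \tag{13}$$

$$\mathcal V_{n+2}(\theta)=\mathcal V_n(\rho^2\theta-\rho^2)+Q(\rho^2\theta-\rho^2)^p\,\mathcal V_{n+1}(-\rho\theta). \tag{14}$$

Define $h_n$ on the disjoint union of $I_1=[-1,0]$ and $I_2=[0,\rho]$ by

$$h_n^1=\mathcal V_n\ \text{ on }I_1,\qquad h_n^2(\theta)=\mathcal V_{n-1}(-\rho\theta)\ \text{ on }I_2.$$

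Then (13) becomes

$$h^1_{n+1}(\theta)=h_n^1(-\rho\theta-1)+Q(-\rho\theta-1)^p\,h_n^2(-\rho\theta),\qquad h^2_{n+1}(\theta)=h_n^1(-\rho\theta).$$

The three affine maps which appear here are contractions, and their images tile $I_1\sqcup I_2$. Their graph has a loop and a cycle of length two, so it is primitive. The weights are positive and Hölder, because $-\rho\theta-1\in[-1,-\rho^2]$ for $\theta\in I_1$. After symbolic coding, the recursion is therefore the iteration of a universal Ruelle operator $\mathscr L$ on a mixing subshift of finite type.

The Ruelle–Perron–Frobenius theorem ([3], Theorem 1.7) provides $\beta_p>0$, a positive function $h_*$ and a probability measure $\mu_*$ such that $\beta_p^{-n}\mathscr L^nh\to\mu_*(h)h_*$ uniformly for every continuous $h$. Since $h_n$ is continuous and positive for large $n$, the assertion for $v=e_0^*$ follows on $[-1,0]$.

For $\theta\in[0,1]$, both arguments on the right of (14) lie in $[-1,0]$. So the convergence extends to $[-1,1]$. In the same way, (14) extends it from $[-r,r]$ to $[-\varphi r,\varphi r]$ for every $r\ge1$. This proves the lemma for $e_0^*$ and, by shifting $n$, for every $e_j^*$.

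As $j\to-\infty$, the cones spanned by $e_j^*$ and $e_{j+1}^*$ exhaust the half-plane $s>0$. Each such pair is a basis of $\Lambda_*$. Thus every $v$ with $s_v>0$ is a finite sum of vectors $e_j^*$, and (11) completes the proof. □

We can now define the constants of Theorem 2:

$$\delta=\alpha\beta_1,\qquad \gamma=|\alpha|\sqrt{\beta_2},\qquad A_1=a_1,\qquad A_2=\sqrt{a_2}.$$

6.3. *Convergence of the process.* Take $q=\varphi^n$ and

$$\xi^n_s=(-\varphi)^nZ_{\varphi^ns}.$$

This is the process of Section 4, reflected when $n$ is odd. The reflection does not affect any of the estimates.

Let $v,v'\in\Lambda_*$ with $s_v<s_{v'}$, and suppose that $(s_v,s_{v'})\times3J$ does not meet $\Lambda_*$. By (12), the corresponding box between the times $t_n(v)$ and $t_1=t_n(v')$ is free for large $n$. On it we use the coordinate

$$y_n(z)=U'(0)\,\alpha^n\,\psi\bigl((-\rho)^n(z-w_{v'})\bigr).$$

Since $\psi=U^{-1}\circ\Psi$ near $0$, we have $y_n(z)\to\Psi(z-w_{v'})$ locally uniformly. It follows that $y_n$ differs from the coordinate of Section 4 by an affine map whose slope is bounded away from $0$ and $\infty$ in absolute value. So (6) and Lemma 2 remain valid, up to the sign of $g_t$, with

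$$g_t(y_n(z))=U'(0)\,\alpha^n\,DF^{t_1-t}\bigl(\psi((-\rho)^nz+t\rho)\bigr).$$

For $v''\in\Lambda_*$ with $s_v\le s_{v''}<s_{v'}$, the definition of $V$ gives, uniformly for $z\in2J$,

$$\sum_{t_n(v'')<t\le t_1}g_t(y_n(z))^p=(1+o(1))\,\alpha^{pn}\,V_{(v'-v'')^n}\bigl((-\rho)^n(z-w_{v''})\bigr). \tag{15}$$

LEMMA 8. *We have $S_1(\varphi^n)\asymp|\delta|^n$ and $S_2(\varphi^n)\asymp\gamma^{2n}$. Moreover, $\delta<-1$ and $\gamma>\varphi^{3/2}$.*

PROOF. Take $v=v''=0$, $v'=e_0^*$ and $J=[-5/8,-3/8]$. The box is free by (9). By Lemmas 1 and 2, the absolute value of the left side of (15) is comparable to $S_p(\varphi^n)$. By Lemma 7, that of the right side is comparable to $(|\alpha|^p\beta_p)^n$.

Since $S_1(q)\ge q^2$, we have $|\delta|\ge\varphi^2$. By (F3), $q\ell_q\to0$ almost everywhere. Fatou's lemma then gives

$$S_2(q)/q^3=\int_0^1(q\ell_q)^{-2}\,d\theta\to\infty .$$

Hence $\gamma^2>\varphi^3$. □

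PROOF OF THEOREM 2. Part (iii) follows from Lemma 8. So Sections 4 and 5 apply, with constants independent of $n$.

*Convergence on one free box.* Consider a box as above. Choose a smooth cutoff $\vartheta$, supported in the interior of $\Psi(2J-w_{v'})$ and equal to $1$ near $\Psi(J-w_{v'})$. Multiply both coefficients of (6) by $\vartheta$. This defines a modified process on the whole line, which can be coupled to agree with the true process until $\xi^n$ leaves $J$.

Divide $[s_v,s_{v'}]$ at times of $\Lambda_*$ into blocks of length at most $h$, and use the corresponding integer times $t_n(\cdot)$. Let $Y^h$ be the Euler scheme which freezes the space variable on each block. Its step from $y$ is Gaussian, with mean and variance

$$y+\vartheta(y)\Bigl(\Delta_n\sum g_t(y)+\tfrac14\,\partial_y\,\varepsilon_n^2\sum g_t(y)^2\Bigr),\qquad \vartheta(y)^2\,\varepsilon_n^2\sum g_t(y)^2, \tag{16}$$

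where the sums run over the block.

Put $\mu_t=\varepsilon_n^2L_t^{-2}+|\Delta_n|L_t^{-1}$. By Lemma 2, the modified drift has sup norm and Lipschitz constant at most $C\mu_t$. The corresponding bound for the diffusion coefficient is $C\sqrt{\mu_t}$. By Lemma 1, the sum of all the $\mu_t$ is bounded, and for large $n$ the sum over one block is at most $Ch^a$. Itô's isometry, the Cauchy–Schwarz inequality and Gronwall's lemma therefore give

$$\mathbb E|Y_{t_1}-Y^h_{t_1}|^2\le Ch^a \tag{17}$$

for the modified process $Y$, uniformly in the starting point and in large $n$.

Now fix the partition. By (15) and Lemma 7, the sums $\Delta_n\sum g_t$ and $\varepsilon_n^2\sum g_t^2$ converge uniformly near the support of $\vartheta$. Their limits are $u_1$ and $u_2^2$ times universal functions. The second sum is bounded in $C^2$ by Lemma 2, so its first derivative converges too. Thus both expressions in (16) converge uniformly.

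It follows that, along any convergent sequence of starting points, the law of $Y^h_{t_1}$ converges to a limit which does not involve $F$. Letting $h\to0$ in (17), we obtain the same conclusion for the modified process. Since $y_n^{-1}$ converges locally uniformly to a universal map, the conclusion also holds in the coordinate $\xi^n$.

*Convergence for all times.* Fix finitely many positive times of $\Lambda_*$, and let $J=[-r,r]$. Add to them the time $0$ and the times of all points of $\Lambda_*$ in the strip $\mathbb R\times3J$, up to the last chosen time. Between consecutive times in this finite list, the box over $J$ is free.

Convergence of kernels along all convergent sequences of starting points is preserved under composition. Hence the finite-dimensional laws of the concatenated modified process converge to a universal limit. By Proposition 1(iv), the modified and true processes differ with probability at most $Ce^{-cr}$. Letting $r\to\infty$, we see that the joint law of $\xi^n$ at the times $\varphi^{-n}t_n(v)$, for any finite set of $v$ with $s_v>0$, converges to a limit depending only on $d$ and $u$.

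Proposition 1(iii) and (iv) and Aldous's criterion [1] show that the continuous processes $\xi^n$ are tight in $C[0,\infty)$. The times $s_v$ are dense, so $\xi^n$ converges in law to a universal continuous process $\xi^u$. The process in part (i) agrees with $\xi^n$ at multiples of $\varphi^{-n}$, and thus has the same limit.

*The long-time constants.* Put $R_n=(-\varphi^2)^n(\bar\rho-\rho)$ and $D_n=\varphi^{3n}D$. By (7) and Proposition 1(iv),

$$|\mathbb E\xi^n_s-sR_n|\le C,\qquad \bigl|\sqrt{\operatorname{Var}\xi^n_s}-\sqrt{sD_n}\bigr|\le C,$$

with $C$ independent of $s$ and $n$. For fixed $s$, the mean and variance of $\xi^n_s$ converge, because Proposition 1(iv) gives uniform integrability. Letting first $n\to\infty$ and then $s\to\infty$, we obtain

$$R_n\to\mathcal R(u):=\lim_{s\to\infty}s^{-1}\mathbb E\xi^u_s,\qquad D_n\to\mathcal D(u):=\lim_{s\to\infty}s^{-1}\operatorname{Var}\xi^u_s .$$

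Theorem 1(i) gives $\mathcal D>0$. Convergence holds along every sequence of rescaled parameters tending to $u$, so $\mathcal R$ and $\mathcal D$ are continuous by a diagonal argument. Finally, viewing the same parameters $(\Delta_n,\varepsilon_n)$ at level $n+1$ replaces $u$ by $(\delta u_1,\gamma u_2)$. This proves (3). □

6.4. *Notes on the scope of the results.* We close with three comments.

- The last step of Lemma 8 applies to every rotation number of bounded type. With Theorem 1, it shows that $D/\varepsilon^2\to\infty$ as $\varepsilon\to0$ when $\Delta=0$. Thus a noisy critical map of bounded type always mixes faster than a rotation with the same noise.
- We have not proved that the periodic function $\Pi$ is nonconstant.
- We have not treated the Lyapunov exponent, which is not a continuous functional of the rescaled path, nor non-Gaussian noise, nor rotation numbers of unbounded type.

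## REFERENCES

[1] Aldous, D. (1978). Stopping times and tightness. *Ann. Probab.* **6** 335–340.

[2] Athreya, K. B. and Ney, P. (1978). A new approach to the limit theory of recurrent Markov chains. *Trans. Amer. Math. Soc.* **245** 493–501.

[3] Bowen, R. (1975). *Equilibrium States and the Ergodic Theory of Anosov Diffeomorphisms. Lecture Notes in Math.* **470**. Springer, Berlin.

[4] Collet, P. and Lesne, A. (1989). Renormalization group analysis of some dynamical systems with noise. *J. Stat. Phys.* **57** 967–992.

[5] Crutchfield, J., Nauenberg, M. and Rudnick, J. (1981). Scaling for external noise at the onset of chaos. *Phys. Rev. Lett.* **46** 933–935.

[6] de Faria, E. and Guarino, P. (2021). Dynamics of multicritical circle maps. arXiv:2103.01153.

[7] de Melo, W. and van Strien, S. (1993). *One-Dimensional Dynamics*. Springer, Berlin.

[8] Díaz-Espinosa, O. and de la Llave, R. (2007). Renormalization and central limit theorem for critical dynamical systems with weak external noise. *J. Mod. Dyn.* **1** 477–543.

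[9] Dzhalilov, A., Mayer, D. and Aliyev, A. (2022). The thermodynamic formalism and central limit theorem for stochastic perturbations of circle maps with a break. arXiv:2205.09398.

[10] Feigenbaum, M. J. and Hasslacher, B. (1982). Irrational decimations and path integrals for external noise. *Phys. Rev. Lett.* **49** 605–609.

[11] Graczyk, J. and Świątek, G. (1993). Singular measures in circle dynamics. *Comm. Math. Phys.* **157** 213–230.

[12] Guarino, P. and de Melo, W. (2017). Rigidity of smooth critical circle maps. *J. Eur. Math. Soc.* **19** 1729–1783.

[13] Hamm, A. and Graham, R. (1992). Scaling for small random perturbations of golden critical circle maps. *Phys. Rev. A* **46** 6323–6333.

[14] Kuznetsov, A. P., Kuznetsov, S. P. and Sedova, J. V. (2006). Effect of noise on the critical golden-mean quasiperiodic dynamics in the circle map. *Phys. A* **359** 48–64.

[15] Mayberry, J. (2009). Gaussian perturbations of circle maps: A spectral approach. *Ann. Appl. Probab.* **19** 1143–1171.

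[16] Ney, P. and Nummelin, E. (1987). Markov additive processes I. Eigenvalue properties and limit theorems. *Ann. Probab.* **15** 561–592.

[17] Ostlund, S., Rand, D., Sethna, J. and Siggia, E. (1983). Universal properties of the transition from quasi-periodicity to chaos in dissipative systems. *Phys. D* **8** 303–342.

[18] Shraiman, B., Wayne, C. E. and Martin, P. C. (1981). Scaling theory for noisy period-doubling transitions to chaos. *Phys. Rev. Lett.* **46** 935–939.

[19] Świątek, G. (1998). On critical circle homeomorphisms. *Bol. Soc. Brasil. Mat.* **29** 329–351.

[20] Vul, E. B., Sinai, Ya. G. and Khanin, K. M. (1984). Feigenbaum universality and the thermodynamic formalism. *Russian Math. Surveys* **39**(3) 1–40.

[21] Yoccoz, J.-C. (1984). Il n'y a pas de contre-exemple de Denjoy analytique. *C. R. Acad. Sci. Paris Sér. I Math.* **298** 141–144.
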